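\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\DC}{\mathcal{D}}
\newcommand{\QC}{\mathcal{Q}}
\newcommand{\Bd}{\mathcal{B}_{\mathrm{diag}}}
\newcommand{\Wd}{\mathcal{W}_{\mathrm{diag}}}
\newcommand{\Sal}{\mathrm{Sal}}
\newcommand{\tSal}{\widetilde{\mathrm{Sal}}}
\newcommand{\Cox}{\mathrm{Cox}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\tw}{\widetilde{w}}
\newcommand{\oL}{\overline{L}}
\newcommand{\Lot}{\otimes^{\mathbf{L}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{\mathbf{dim}}
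\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}

\begin{document}

\title[Diagrammatics for Coxeter and braid groups: a short proof]
{A short proof of the diagrammatic presentations of Coxeter groups and their braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the Elias--Williamson presentations of Coxeter and braid 2-groups, for every Coxeter system. The main step is an induction on sublevel sets in the Artin complex. It also gives a simpler proof of the $K(\pi,1)$-conjecture, recently established by OpenAI.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

\subsection{Strict group actions}

Suppose that a group $G$ is given by generators and relations, and that we want it to act on a category. An autoequivalence for each generator and an isomorphism for each relation give only a weak action, since two chains of relations between the same pair of words may produce different isomorphisms. To obtain a strict action one must check further identities. Topologically, they are 3-cells which kill $\pi_2$ of the presentation complex.

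Elias and Williamson \cite{EW} listed such identities for a Coxeter group $W$ and its braid group $B_W$. Beyond the formal rules of a planar calculus, there is one for each finite standard parabolic subgroup of rank three. The goal of this paper is a short and complete proof that their list suffices.

\subsection{The $K(\pi,1)$ conjecturette}

Nearly all of the difficulty lies with $B_W$. There the theorem amounts to the vanishing of $\pi_2$ of the Salvetti complex, which is called the \emph{$K(\pi,1)$-conjecturette} in \cite[\S1.5]{EW}. That paper does not prove the vanishing, but attributes it to Digne and Michel \cite[\S6]{DM}. Their result, like those of Deligne \cite{De2} and of Gaussent, Guiraud and Malbos \cite{GGM}, applies to the positive monoid. For finite $W$ one passes to the group by inverting a central element. We do not know how to make this passage for infinite $W$, and we do not use these results.

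The $K(\pi,1)$-conjecture asserts that the Salvetti complex is aspherical. Deligne \cite{De} proved it for finite $W$, and further classes were treated in \cite{CD,PS,HP,HH}, among other papers. The general case was proved in a preprint of OpenAI \cite{OA1} dated September 2026. It is the only complete proof of the conjecturette that we know, and it is the closest work to ours.

The proof in \cite{OA1} lets $B_W$ act on complexes over a framed version of the fusion-category zigzag algebra of Heng and Licata \cite{HL}. Weighted counts of generators, taken layer by layer and extended harmonically, are used to well-order the cosets of finite type. Two estimates then control the links. The \emph{two-point estimate} compares two local minima by means of a three-step tensor filtration, after which a detector for parabolic subgroups shows that they coincide. The \emph{isolated-layer obstruction} handles the ties caused by affine subdiagrams, by a Hom calculation and a sequence of twists through the lower layers.

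\subsection{Folding and thresholds}

Several ideas in this paper are taken from \cite{OA1}: the framing vertex, the weighted size of the top layer, its comparison with a harmonic vector, the strict and closed sublevels, the convex hull of the dimension vectors of subobjects, and the use of connectedness to exclude a second minimum. Our contribution is to make both estimates, the detector and the well-order unnecessary. There are two observations.

The first is a folding argument. We let $B_W$ act on the derived category of a preprojective algebra, where layers are cohomology modules and a generator acts by tensoring with an ideal $I_s$. Because $I_s^2=I_s$, replacing $\sigma_s^2$ by $\sigma_s$ in a positive braid cannot enlarge the top cohomology. In finite type this lets us move any two vertices of a sublevel set into a single copy of the Coxeter complex, on which the sublevel set is convex. This replaces the two-point estimate and the detector.

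The second is to use all proper parabolic subgroups, and to measure heights against an arbitrary \emph{subharmonic} threshold. Subharmonicity passes to links. By induction on the rank, raising the threshold may create new components, but it never joins old ones or changes their homotopy type. In irreducible infinite type the threshold can be raised until the sublevel set is the whole complex, which is connected. Hence there was never more than one component. This replaces the isolated-layer obstruction, and affine subdiagrams need no separate treatment.

\subsection{Results}

Let $(W,S)$ be a Coxeter system with $S$ finite and nonempty. A subset $T\subset S$ is \emph{finitary} if $W_T$ is finite. For a group $G$, let $\Omega G$ be the monoidal category whose objects are the elements of $G$ and whose only morphisms are identities. A strict action of $G$ is a monoidal functor from $\Omega G$ to a category of autoequivalences. The next definition is that of \cite[\S1.7]{EW}, where the relations are drawn.

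\begin{defn}
The objects of the monoidal category $\Bd$ are the words in $S\cup S^{-1}$. A morphism is a graph in the planar strip, up to isotopy, whose edges are oriented and colored by $S$. Circles are allowed. Each vertex has valence $2m_{st}$ for some $m_{st}<\infty$, and represents one of the two arrows $sts\cdots\rightleftarrows tst\cdots$. There are two kinds of relations.
\begin{enumerate}
\item The \emph{standard relations}. An empty circle may be erased. Two neighboring strands of the same color and opposite directions may be reconnected (\emph{bridged}). The two arrows $sts\cdots\rightleftarrows tst\cdots$ are mutually inverse.
\item The \emph{generalized Zamolodzhikov relations}. If $T$ is finitary of rank three, the reflecting planes of $W_T$ cut out a graph on the 2-sphere. Color each edge by its type and co-orient it away from the fundamental chamber. The relation equates one half of this graph with the mirror image of the other. Modulo the standard relations, it says that the closed diagram $Z_T$, obtained by puncturing the sphere in the fundamental chamber, equals the empty diagram.
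\end{enumerate}
The monoidal category $\Wd$ is defined in the same way, with words in $S$ as objects and with all orientations omitted.
\end{defn}

\begin{thm}\label{thm:braid}
The natural monoidal functor $\Bd\to\Omega B_W$ is an equivalence.
\end{thm}

\begin{thm}\label{thm:cox}
The natural monoidal functor $\Wd\to\Omega W$ is an equivalence.
\end{thm}

\begin{remark}
A diagram uses finitely many colors, so both theorems follow for infinite $S$ as well.
\end{remark}

\subsection{Organization of the paper}

Part 1 consists of known reductions, from diagrams to $\pi_2$ (\S\ref{sec:igusa}) and from the Salvetti complex to the Artin complex (\S\ref{sec:top}). Part 2 sets up the action (\S\ref{sec:action}), gives the main argument (\S\ref{sec:sub}), and deduces the two theorems (\S\ref{sec:braid}, \S\ref{sec:cox}). For Theorem \ref{thm:cox} alone, one can go directly from Lemma \ref{lem:easy} to \S\ref{sec:cox}.

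Apart from textbook material we quote four results, namely Theorems \ref{thm:fenn}, \ref{thm:vdl}, \ref{thm:garside} and \ref{thm:birs}. No result of \cite{EW} or \cite{OA1}, and no case of the $K(\pi,1)$-conjecture, is assumed.

\part{Topology and diagrammatics}

\section{Igusa diagrams}\label{sec:igusa}

Let $Y$ be a cell complex with one 0-cell, whose 2-skeleton $Y^2$ is the complex of a group presentation. A \emph{closed diagram over $Y$} is a finite planar graph, possibly with circles, whose edges are oriented and labeled by 1-cells. Each vertex carries a 2-cell, a sign and a marked corner. The word read around the vertex from that corner must be the corresponding relator or its inverse, according to the sign. Such a diagram describes a based map $S^2\to Y^2$.

\begin{thm}[{see \cite[\S\S2.3--2.4]{Fenn} or \cite{BP}}]\label{thm:fenn}
The group $\pi_2(Y^2)$ is the set of closed diagrams modulo isotopy and three moves: erasing an empty circle, bridging, and erasing a pair of mirror-image vertices which are joined by all their edges and marked in the same region. Addition is juxtaposition, and $\pi_1$ acts by surrounding a diagram with circles.
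\end{thm}

The kernel of $\pi_2(Y^2)\to\pi_2(Y)$ is generated, as a $\pi_1$-module, by the attaching maps of the 3-cells. So if $\pi_2(Y)=0$, any closed diagram can be made empty by these moves and their inverses, together with inserting and erasing diagrams which represent the attaching maps.

\begin{lemma}\label{lem:closed}
To prove Theorem \ref{thm:braid} or \ref{thm:cox}, it suffices to show that every closed diagram in the category equals the empty diagram.
\end{lemma}

\begin{proof}
The standard relations make cups, caps and vertices invertible. Thus every morphism is invertible, and two words are isomorphic exactly when they are equal in the group. So the functor is full and essentially surjective. Every object has a tensor inverse, so its automorphism group is isomorphic to that of the empty word. If this group is trivial, the functor is faithful.
\end{proof}

\section{Coxeter groups and topology}\label{sec:top}

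\subsection{Coxeter groups and braid groups}

We refer to \cite{Hum} for Coxeter groups. Write $\sigma_s$ for the generators of $B_W$, and $\tw$ for the positive lift of $w\in W$. For $T\subset S$, let $B_T$ and $B_T^+$ be the subgroup and the submonoid generated by the $\sigma_t$ with $t\in T$. If $T$ is finitary, $w_T$ is the longest element of $W_T$. We abbreviate $T\setminus\{t\}$ to $T-t$.

\begin{thm}[{van der Lek \cite[Theorem II.4.13]{vdL}; see also \cite{CP}}]\label{thm:vdl}
The group $B_T$ is the braid group of $(W_T,T)$, and $B_T\cap B_R=B_{T\cap R}$ for all $T,R\subset S$.
\end{thm}

\begin{thm}[Brieskorn--Saito \cite{BS}, Deligne \cite{De}]\label{thm:garside}
Let $T$ be finitary. Then $\tw_T^2$ is central in $B_T$, and $B_T$ is the increasing union of the sets $\tw_T^{-2n}B_T^+$. For $R\subset T$, an element of $B_T^+$ is left divisible in $B_T^+$ by $\tw_R$ if and only if it is left divisible by $\sigma_s$ for every $s\in R$. The same holds on the right.
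\end{thm}

\subsection{The dual Coxeter complex and the Salvetti complex}

For finitary $T$, let $P_T$ be the convex hull of a generic orbit in the reflection representation of $W_T$. Its faces correspond to the cosets $uW_R\subset W_T$. The \emph{completed dual Coxeter complex} $\Cox$, also called the Davis complex \cite{Da}, has vertex set $W$ and a cell $P_T$ for each coset $wW_T$ with $T$ finitary.

The \emph{Salvetti complex} $\Sal$ \cite{Sa} has one cell $P_T$ for each finitary $T$. The face $uW_R$, with $u$ minimal in its coset, is glued to $P_R$ by means of $u$. The 2-skeleton is the presentation complex of $B_W$. The universal cover $\tSal$ therefore has a cell $(g,T)$ for each $g\in B_W$ and each finitary $T$. This cell is an embedded copy of $P_T$, with faces $(g\widetilde u,R)$ and with vertices $g\tw$ for $w\in W_T$.

The following is classical; compare \cite{Da,De,Pa}.

\begin{lemma}\label{lem:easy}
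The complex $\Cox$ is contractible. If $W$ is finite, so is $\tSal$.
\end{lemma}

\begin{proof}
Build $\Cox$ by adding its vertices in order of length. Let $w\ne1$, and let $R$ be its right descent set, which is nonempty and finitary. The cells with longest vertex $w$ are the $wW_T$ with $T\subset R$, that is, the faces of the polytope $wW_R$ which contain $w$. This polytope deformation retracts onto the union of its other faces. So adding $w$ does not change the homotopy type.

Let $W$ be finite. The same argument contracts the subcomplex of $\tSal$ formed by the cells $(g,T)$ with $g$ positive. Indeed, by Theorem \ref{thm:garside}, its cells with longest vertex $a$ are the faces of $(a\tw_R^{-1},R)$ which contain $a$, where $R$ is the set of $s$ such that $\sigma_s$ right divides $a$. By the same theorem, $\tSal$ is an increasing union of translates of this subcomplex.
\end{proof}

\subsection{The Artin complex}\label{subsec:artin}

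\begin{defn}
Let $T\subset S$. The vertices of \emph{type} $t\in T$ of the \emph{Artin complex} $\AC_T$ are the cosets $B_{T-t}\,g$ with $g\in B_T$. A set of vertices spans a simplex if the cosets have a common element.
\end{defn}

Two vertices of the same type are never adjacent. If $|T|\ge2$ then $\AC_T$ is connected, because the maximal simplices given by $g$ and $\sigma_sg$ share a vertex. If $T$ is the disjoint union of two commuting subsets $T_1$ and $T_2$, then $\AC_T$ is the join $\AC_{T_1}*\AC_{T_2}$. Finally, by Theorem \ref{thm:vdl}, the map $B_{T-t-r}\,a\mapsto B_{T-r}\,ag$ identifies $\AC_{T-t}$ with the link of $B_{T-t}\,g$.

\begin{lemma}[Godelle--Paris \cite{GP}]\label{lem:nerve}
If $\AC_T$ is contractible for every non-finitary $T\subset S$, then $\tSal$ is contractible.
\end{lemma}

\begin{proof}
We induct on $|S|$. By Lemma \ref{lem:easy} we may assume that $W$ is infinite. For $R\subsetneq S$, let $Y(gB_R)$ be the subcomplex of cells $(a,T)$ with $a\in gB_R$ and $T\subset R$. By Theorem \ref{thm:vdl} it is a copy of the complex $\tSal$ of $W_R$, so it is contractible. The subcomplexes $Y(gB_{S-s})$ cover $\tSal$. Several of them meet exactly when their cosets do, and by Theorem \ref{thm:vdl} the intersection is then some $Y(gB_R)$. So $\tSal$ is homotopy equivalent to the nerve of this cover, which inversion identifies with $\AC_S$.
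\end{proof}

\part{Braid groups and Coxeter groups}

\section{An action of the braid group}\label{sec:action}

\subsection{Unfolding}

Let $\hS=S\sqcup\{o\}$, where $m_{os}=\infty$ for all $s\in S$. We call $o$ the \emph{framing}. Put $c_{ss}=0$, and $c_{st}=2\cos(\pi/m_{st})$ for $s\ne t$, so that $c_{st}=2$ if $m_{st}=\infty$. For $T\subset S$, let $\partial T$ be the set of $s\in\hS\setminus T$ with $c_{st}\neq0$ for some $t\in T$.

The group $W$ acts on $\R^{\hS}$, whose basis vectors $\alpha_s$ are the simple roots. The reflection $s$ changes only the coordinate $s$, by the rule
\[ (sz)_s=-z_s+\sum_{t\in\hS}c_{st}z_t. \]
Inequalities between vectors are meant coordinatewise.

We realize the numbers $c_{st}$ by a weighted graph. Unfoldings of this kind are well known; see \cite{Cr,HL} and \cite[\S2]{OA2}. Let $F$ be the set of families of integers $p=(p_{st})$, indexed by the pairs $\{s,t\}$ with $2\le m_{st}<\infty$, such that $0<p_{st}<m_{st}$. The graph $\Gamma$ has vertex set $\hS\times F$. The vertex $i=(s,p)$ has \emph{color} $s$ and \emph{weight}
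\[ d_i=\prod_{\{r,t\}}\sin(\pi p_{rt}/m_{rt})>0. \]
Let $s\ne t$. If $m_{st}=\infty$, join $(s,p)$ to $(t,p)$ by two edges. Otherwise, join $(s,p)$ to $(t,p')$ by one edge whenever $p'$ is obtained from $p$ by changing $p_{st}$ by $\pm1$. The framing makes $\Gamma$ connected and not of Dynkin type. Let $a_{ij}$ be the number of edges between $i$ and $j$. The identity $\sin(n-1)\theta+\sin(n+1)\theta=2\cos\theta\sin n\theta$ gives
\begin{equation}\label{eq:weights}
\sum_{i\text{ of color }s}a_{ij}d_i=c_{st}d_j\qquad\text{for $j$ of color $t$}.
\end{equation}

Let $W_\Gamma$ be the Weyl group of $\Gamma$, with simple roots $\alpha_i$ and simple reflections $\rho_i$. Let $\rho_s$ be the product of the commuting reflections of color $s$. If $m_{st}<\infty$, the colors $s$ and $t$ span a disjoint union of paths with $m_{st}-1$ vertices. On each path $\rho_s\rho_t$ is a Coxeter element, so it has order $m_{st}$. We obtain a homomorphism $w\mapsto\rho_w$ from $W$ to $W_\Gamma$.

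By \eqref{eq:weights}, the linear map sending $\alpha_i$ to $d_i\alpha_s$, for $i$ of color $s$, intertwines $\rho_w$ with $w$. If $\ell(ws)>\ell(w)$ then $w\alpha_s$ is positive, and hence so is the root $\rho_w\alpha_i$ for every $i$ of color $s$. These $\alpha_i$ are mutually orthogonal. It follows that substituting $\rho_s$ for $s$ takes reduced expressions to reduced expressions.

\subsection{The preprojective algebra}

Let $\Pi$ be the completed preprojective algebra of $\Gamma$ over $\mathbb C$. Thus one orients $\Gamma$, adds a reverse $a^*$ for each arrow $a$, and imposes $\sum_a(aa^*-a^*a)=0$ on the completed path algebra. Each vertex $i$ gives an idempotent $e_i$ and a one-dimensional module $E_i$, and these are all the simple modules. The annihilator of $E_i$ is the idempotent ideal $I_i=\Pi(1-e_i)\Pi$.

Let $\DC$ be the derived category of complexes of left $\Pi$-modules with finite-dimensional total cohomology. Let $\DC^{\le0}$ consist of those with no cohomology in positive degrees. All tensor products are over $\Pi$.

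\begin{thm}[{Buan--Iyama--Reiten--Scott \cite[\S III.1]{BIRS}; see also \cite[\S5]{BKT}}]\label{thm:birs}
The following hold for any finite connected graph without loops which is not of Dynkin type.
\begin{enumerate}
\item We have $e_jI_i=e_j\Pi$ for $j\ne i$, and there is an exact sequence of right modules
\[ 0\to e_i\Pi\to\bigoplus_j(e_j\Pi)^{a_{ij}}\to e_iI_i\to0. \]
\item For a reduced expression $\rho=\rho_{i_1}\cdots\rho_{i_n}$, the ideal $I=I_{i_1}\cdots I_{i_n}$ depends only on $\rho$ and has finite codimension. Multiplication identifies it with $I_{i_1}\Lot\cdots\Lot I_{i_n}$.
\item The bimodule $I$ is tilting, of projective dimension at most one on each side. The functor $I\Lot-$ is an autoequivalence of $\DC$, with inverse $\RHom(I,-)$.
\end{enumerate}
\end{thm}

For $w\in W$, let $I_w$ be the ideal attached to $\rho_w$. Since reduced expressions unfold to reduced expressions, the functors $I_s\Lot-$ satisfy the braid relations up to isomorphism. So $B_W$ acts on the isomorphism classes of objects of $\DC$, with $\tw X=I_w\Lot X$. We need only this weak action. The ideal $I_s$ is a product of distinct commuting idempotent ideals of codimension one, so
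\begin{equation}\label{eq:Is}
I_s^2=I_s,\qquad \Pi/I_s\cong\bigoplus_{i\text{ of color }s}E_i.
\end{equation}

From now on a \emph{module} is a finite-dimensional left $\Pi$-module. Its dimension vector $\dv M\in\R^{\hS}$ has coordinates
\[ \dv_sM=\sum_{i\text{ of color }s}d_i\dim e_iM. \]
We say that $M$ is \emph{supported on} $T$, or \emph{vanishes on} $T$, if this is true of $\dv M$. Theorem \ref{thm:birs} has three immediate consequences.
\begin{enumerate}
\item[(P1)] If $g\in B_T$ and $s\notin T$, then $\dv_sH^k(gX)=\dv_sH^k(X)$ for all $k$.
\item[(P2)] If $M$ is a module, then $\tw M$ has cohomology only in degrees $-1,0$, and $\tw^{-1}M$ only in degrees $0,1$. Moreover
\[ \dv H^0(\tw M)-\dv H^{-1}(\tw M)=w\dv M. \]
\item[(P3)] If $X\in\DC^{\le0}$, then $\tw X\in\DC^{\le0}$ and $H^0(\tw X)=I_w\otimes H^0(X)$.
\end{enumerate}
For the formula in (P2), part (1) shows that $I_i\Lot-$ acts on unweighted Euler characteristics by $\rho_i$. Now apply \eqref{eq:weights}.

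\subsection{Top cohomology}

We need four lemmas. The first is the source of the folding argument.

\begin{lemma}\label{lem:fold}
If $X\in\DC^{\le0}$ and $a$ is a positive braid, then
\[ \dv H^0(a\sigma_s^2X)\ge\dv H^0(a\sigma_sX). \]
\end{lemma}

\begin{proof}
Multiplication $I_s\otimes I_s\to I_s$ is onto by \eqref{eq:Is}. Apply (P3) and the right exactness of tensor products.
\end{proof}

The next lemma belongs to the theory of Harder--Narasimhan polytopes \cite{BKT}. For a module $M$, let $\QC_T(M)$ be the finite set of vectors $\dv M/M'$, where $M'$ ranges over the submodules supported on $T$.

\begin{lemma}\label{lem:convex}
Let $w\in W_T$. Then $\dv(I_w\otimes M)\ge wq$ for all $q\in\QC_T(M)$, and equality of vectors holds for some $q$.
\end{lemma}

\begin{proof}
If $M''$ is a quotient of $M$, then $\dv(I_w\otimes M)\ge\dv(I_w\otimes M'')\ge w\dv M''$, by right exactness and (P2). For equality, apply $\tw^{-1}$ to the truncation triangle
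\[ H^{-1}(\tw M)[1]\to\tw M\to I_w\otimes M. \]
We get a triangle $M'\to M\to M''$, with $M'$ in degrees $-1,0$ and $M''$ in degrees $0,1$. By the long exact sequence, it is a short exact sequence of modules. Since $\tw M''=I_w\otimes M$, (P2) gives $\dv(I_w\otimes M)=w\dv M''$. By (P1), $\dv M''$ agrees with $\dv M$ outside $T$, so $M'$ is supported on $T$.
\end{proof}

For finitary $T$ and $X\in\DC$, put
\[ G_T(X)=\{g\in B_T : gX\in\DC^{\le0}\}. \]
By (P3), this set is stable under left multiplication by $B_T^+$. Reading divisibility from extreme cohomology, as we do next, is an idea of Brav and Thomas \cite{BT}.

\begin{lemma}\label{lem:lower}
For any $g,g'\in G_T(X)$ there is $g_0\in G_T(X)$ with $g,g'\in B_T^+g_0$.
\end{lemma}

\begin{proof}
Let $Y\in\DC^{\le0}$. By (P2), the only possible cohomology of $\tw^{-1}Y$ in positive degree is
\[ H^1(\tw^{-1}Y)=\Ext^1(I_w,H^0Y)=\Ext^2(\Pi/I_w,H^0Y). \]
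Suppose that this vanishes for $w=s$ and for $w=t$, where $s,t\in T$. By \eqref{eq:Is}, $\Ext^2(E_i,H^0Y)=0$ for all $i$ of these two colors. For $w=w_{\{s,t\}}$, every composition factor of $\Pi/I_w$ is such an $E_i$, since all the other $e_j$ lie in $I_w$. Hence $\tw_{\{s,t\}}^{-1}Y\in\DC^{\le0}$.

By Theorem \ref{thm:garside} there is a central element $z\in B_T$ such that $zg^{\pm1}$ and $z(g')^{\pm1}$ lie in $B_T^+$. Let $G'=G_T(X)\cap B_T^+z^{-1}$, which is stable under $B_T^+$. For $s\in T$, draw an arrow $a\to\sigma_s^{-1}a$ whenever both ends lie in $G'$. Every directed path is finite, because the length of $az$ decreases along it. Suppose there are arrows from $a$ to $\sigma_s^{-1}a$ and to $\sigma_t^{-1}a$. Then $\tw_{\{s,t\}}^{-1}a\in G'$, by the first paragraph and Theorem \ref{thm:garside}, and both arrows extend to paths ending there. By Newman's diamond lemma, all maximal paths from $z\in G'$ end at the same element $g_0$. One such path passes through $g$, and one through $g'$.
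\end{proof}

\begin{lemma}\label{lem:cap}
Let $T$ be finitary and $X\in\DC$.
\begin{enumerate}
\item If $H^{>0}(X)$ is supported on $T$, then $G_T(X)\ne\emptyset$.
\item If $H^{>0}(X)$ vanishes on $\partial T$, there is $X'\in\DC$, with $H^{>0}(X')$ supported on $T$, such that $\dv H^k(gX')$ and $\dv H^k(gX)$ agree on $T\cup\partial T$ for all $k$ and all $g\in B_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on the top degree $n$ of the cohomology of $X$. Both parts are trivial if $X\in\DC^{\le0}$, so let $n>0$. By (P3) and Lemma \ref{lem:convex}, $\tw_TX$ has no cohomology above degree $n$, and $M=H^n(\tw_TX)$ has dimension vector $w_Tq$ for some $q\ge0$ which vanishes on $\partial T$. Now $w_T$ makes $\alpha_t$ negative for $t\in T$, and fixes $\alpha_s$ for $s\notin T\cup\partial T$. So $M$ vanishes on $T\cup\partial T$.

In case (1), $M$ is also supported on $T$ by (P1). Thus $M=0$, and induction applies to $\tw_TX$.

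In case (2), Theorem \ref{thm:birs}(1) shows that $I_i\Lot M\to M$ is an isomorphism whenever the color of $i$ is in $T$. Thus $gM\cong M$ for all $g\in B_T$. Let $Y=\tau_{<n}(\tw_TX)$. The triangle $gY\to g\tw_TX\to gM[-n]$ shows that $\dv H^k(gY)$ and $\dv H^k(g\tw_TX)$ agree on $T\cup\partial T$. Induction provides $Y'$ for $Y$, and by (P1) we may take $X'=\tw_T^{-1}Y'$.
\end{proof}

\section{Sublevel complexes}\label{sec:sub}

\subsection{Heights and thresholds}

For $X\in\DC$ and $s\in\hS$, put
\[ \hgt_s(X)=\begin{cases}\dv_sH^0(X)&\text{if }\dv_sH^k(X)=0\text{ for all }k>0,\\ \infty&\text{otherwise.}\end{cases} \]
Fix $T\subset S$ and $X$. The \emph{height} of a vertex $v=B_{T-t}\,g$ of $\AC_T$ is $\hgt(v)=\hgt_t(gX)$. This is well defined by (P1). A finite height is a sum of weights $d_i$, so only finitely many values occur below any given real number.

\begin{defn}
Suppose that $\hgt_s(X)<\infty$ for all $s\in\partial T$. A \emph{threshold} for $(T,X)$ is a vector $y\in\R^T$ which is subharmonic, in the sense that
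\begin{equation}\label{eq:threshold}
2y_t\le\sum_{r\in T}c_{tr}y_r+\sum_{s\in\partial T}c_{ts}\hgt_s(X)\qquad\text{for all }t\in T.
\end{equation}
A vertex $v$ of type $t$ is \emph{low} if $\hgt(v)<y_t$, and \emph{tied} if $\hgt(v)=y_t$. Let $L(y)$ be the full subcomplex of $\AC_T$ on the low vertices, and $\oL(y)$ the full subcomplex on the low and tied vertices. A \emph{sublevel complex} for $y$ is any full subcomplex between $L(y)$ and $\oL(y)$.
\end{defn}

\begin{thm}\label{thm:sub}
Let $T\subset S$.
\begin{enumerate}
\item If $y$ is a threshold for $(T,X)$ and $L(y)\neq\emptyset$, then every sublevel complex for $y$ is contractible.
\item If $T$ is not finitary, then $\AC_T$ is contractible.
\end{enumerate}
\end{thm}

Write \eqref{eq:threshold} as $C_Ty\le\beta$, where $C_T=2\,\mathrm{Id}-(c_{tr})_{t,r\in T}$ and $\beta\ge0$. Recall that $T$ is finitary exactly when $C_T$ is positive definite. For irreducible $T$, the Perron--Frobenius theorem gives two cases.
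\begin{itemize}
\item If $T$ is finitary, all entries of $C_T^{-1}$ are positive. So the \emph{harmonic} threshold $h=C_T^{-1}\beta$ strictly exceeds every other threshold in every coordinate.
\item Otherwise there is $\delta\in\R^T$, with all coordinates positive, such that $C_T\delta\le0$. Adding a positive multiple of $\delta$ to a threshold gives a threshold.
\end{itemize}

\begin{ex}
Let $S=T=\{s\}$, and let $X$ be the simple module of color $o$. The vertices of $\AC_T$ are the braids $\sigma_s^n$. The height is $0$ for $n=0$, is $2$ for $n=-1$ and for $n\ge1$, and is $\infty$ for $n\le-2$. Here $h=1$, and $\oL(h)$ is a point.
\end{ex}

\subsection{Folding}

\begin{prop}\label{prop:conn}
Let $T$ be irreducible and finitary, and let $h$ be the harmonic threshold for $(T,X)$. If $L(h)\ne\emptyset$, then $\oL(h)$ is connected.
\end{prop}

\begin{proof}
By Lemma \ref{lem:cap}(2) we may assume that $H^{>0}(X)$ is supported on $T$. Put $G=G_T(X)$. Every vertex $B_{T-t}\,g$ of finite height contains an element of $G$, by Lemma \ref{lem:cap}(1) applied to $T-t$ and $gX$. Extend $h$ to $\hS$ by putting $h_s=\hgt_s(X)$ for $s\notin T$. Harmonicity says that $W_T$ fixes $h$.

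\smallskip\noindent\emph{Step 1: convexity.}
For $t\in T$ and $w\in W_T$, consider the linear form $\lambda_{t,w}(z)=(wz)_t$ on $\R^T$. These forms are the vertices of the Coxeter complex of $W_T$. Precisely, $\lambda_{t,w}$ corresponds to the coset $W_{T-t}\,w$, and for fixed $w$ the $\lambda_{t,w}$ span a Weyl chamber in $(\R^T)^*$. For $g\in G$, define a simplicial map from the Coxeter complex to $\AC_T$ by
\[ \phi_g(\lambda_{t,w})=B_{T-t}\,\tw g. \]
It is well defined because $\widetilde{sw}=\sigma_s^{\pm1}\tw$. Define a convex function on $(\R^T)^*$ by
\[ f_g(\lambda)=\max\{\lambda(q-h) : q\in\QC_T(H^0(gX))\}, \]
noting that $q-h\in\R^T$ by (P1). By (P3) and Lemma \ref{lem:convex}, $f_g$ is linear on each chamber, and
\[ f_g(\lambda_{t,w})=\hgt(\phi_g(\lambda_{t,w}))-h_t. \]
So $\phi_g$ sends the vertices in the convex cone $K_g=\{f_g\le0\}$ into $\oL(h)$. We claim:
\begin{enumerate}
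\item[(a)] If $K_g$ is not a line, the images of these vertices lie in one component of $\oL(h)$.
\item[(b)] If $K_g$ is a line, then $f_g$ vanishes on it, and it is spanned by a coordinate form $\lambda_{r,1}$.
\end{enumerate}
In case (a), $K_g\setminus\{0\}$ is connected or empty. Since $f_g$ is linear on chambers, this set is covered by the open stars of the vertices in $K_g$. The open stars of two vertices meet only if the vertices are adjacent, and (a) follows.

In case (b), $K_g$ annihilates every $q-h$. Let $J$ be the support of the largest submodule of $H^0(gX)$ which is supported on $T$. A composition series of this submodule shows that the differences of the vectors $q$ span $\R^J$. Thus $K_g$ lies in the annihilator $V$ of $\R^J$, and $f_g$ is linear on $V$. So the line $K_g$ contains a closed half-space of $V$. Hence $\dim V=1$, which gives (b).

\smallskip\noindent\emph{Step 2: rank one.}
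Let $T=\{s\}$, so that the vertices of $\oL(h)$ are elements of $G$. For $g\in G$ and $n\ge1$, Lemma \ref{lem:fold} and the convexity of $f_g$ give
\[ \hgt(g)+\hgt(\sigma_s^ng)\ge\hgt(g)+\hgt(\sigma_sg)\ge2h_s. \]
So a low vertex is the only vertex of $\oL(h)$. From now on, assume $|T|\ge2$.

\smallskip\noindent\emph{Step 3: one fold.}
Let $g'\in G$, $s\in T$ and $g=\sigma_sg'$, and let $\lambda$ be a vertex in $K_g$. We claim that there is a vertex $\lambda'$ with $f_{g'}(\lambda')\le f_g(\lambda)$, such that $\phi_{g'}(\lambda')$ and $\phi_g(\lambda)$ lie in the same component of $\oL(h)$.

Choose $t$ and $w$ with $\ell(ws)>\ell(w)$ such that $\lambda$ is either $\mu=\lambda_{t,w}$ or $\mu\circ s=\lambda_{t,ws}$. Take $\lambda'=\lambda_{t,ws}$. Since $\widetilde{ws}\,g'=\tw g$, we have $\phi_{g'}(\lambda')=\phi_g(\mu)$ and $f_{g'}(\lambda')=f_g(\mu)$. This proves the claim if $\lambda=\mu$.

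Suppose that $\lambda=\mu\circ s\neq\mu$. Lemma \ref{lem:fold}, applied to $\tw$ and $g'X$, gives $f_g(\mu)\le f_g(\lambda)$. So $\mu\in K_g$, and by (a) it remains to see that $K_g$ is not a line. If it were, $s$ would preserve it and act on it nontrivially. By (b) it would then be spanned by $\lambda_{s,1}$, because $s$ fixes the other coordinate forms. But $s$ has a neighbor in $T$, so $\lambda_{s,1}\circ s$ is not proportional to $\lambda_{s,1}$.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $u$ be a low vertex and $v$ any vertex of $\oL(h)$. Choose $g_u\in u\cap G$ and $g_v\in v\cap G$. Then $u$ is in the image of $\phi_{g_u}$, and $v$ in that of $\phi_{g_v}$. Lemma \ref{lem:lower} gives $g_0\in G$ with $g_u,g_v\in B_T^+g_0$. We can pass from $g_u$ or $g_v$ to $g_0$ inside $G$, removing one generator at a time. By Step 3, $u$ and $v$ are joined in $\oL(h)$ to vertices $\phi_{g_0}(\lambda_u)$ and $\phi_{g_0}(\lambda_v)$, where $f_{g_0}(\lambda_u)<0$ and $f_{g_0}(\lambda_v)\le0$. By (b), $K_{g_0}$ is not a line. By (a), $u$ and $v$ lie in the same component.
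\end{proof}

\subsection{Raising the threshold}

What follows is Morse theory in the style of Bestvina and Brady \cite{BB}. Call an inclusion of complexes \emph{good} if it is a homotopy equivalence onto a union of components. Good inclusions are closed under composition, and under passing to the union of an increasing sequence. A good inclusion of a nonempty complex into a connected one is a homotopy equivalence.

\begin{proof}[Proof of Theorem \ref{thm:sub}]
We induct on $|T|$, for all $X$ at once. For empty $T$ there is nothing to prove.

Suppose that $T$ is reducible. Then $\AC_T$ is the join of the complexes $\AC_{T_i}$ of its irreducible components, and $y$ restricts to a threshold for each $(T_i,X)$. A sublevel complex for $y$ is a join of sublevel complexes for these restrictions. One factor has a low vertex, so it is contractible, and hence so is the join. Part (2) follows in the same way. So let $T$ be irreducible.

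\smallskip\noindent\emph{Step 1: for any threshold $y$ and any sublevel complex $N$ for $y$, the inclusion $L(y)\subset N$ is good.}
Let $v=B_{T-t}\,g$ be tied. Its link is $\AC_{T-t}$, with the heights defined by $gX$. Since $\hgt_t(gX)=y_t$, the restriction of $y$ is a threshold for $(T-t,gX)$. Call $v$ \emph{attached} if it has a low neighbor. By induction, an attached vertex has contractible link in every sublevel complex containing it. So we can add the attached vertices of $N$ to $L(y)$ one at a time without changing the homotopy type.

Now let $v$ be attached, and let $v'$ be a tied neighbor of $v$. Consider the link of $v$ in the full subcomplex spanned by $L(y)$, $v$ and $v'$. It is connected, and its vertices are $v'$ and a nonempty set of low vertices. So $v'$ is attached too. Thus an unattached tied vertex has no low or attached neighbor, and these vertices span a union of components of $N$. This proves Step 1.

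If $L(y)$ is nonempty and $\oL(y)$ is connected, it also follows that every tied vertex is attached, so that $N\simeq L(y)$. To prove (1), it is therefore enough to show that $\oL(y)$ is connected and $L(y)$ is contractible.

\smallskip\noindent\emph{Step 2: if $y\le y'$ are thresholds, the inclusion $L(y)\subset L(y')$ is good.}
The segment from $y$ to $y'$ consists of thresholds. Subdivide it at points $y=y^0,y^1,\dots,y^n=y'$, so that no height lies strictly between $y^k_t$ and $y^{k+1}_t$ for any $k$ and $t$. Then $L(y^{k+1})$ is a sublevel complex for $y^k$, and Step 1 applies.

\smallskip\noindent\emph{Step 3: the finitary case.}
Let $L(y)\ne\emptyset$. Then $L(h)\ne\emptyset$, so $\oL(h)$ is connected by Proposition \ref{prop:conn}. By Steps 1 and 2, $L(y')\simeq\oL(h)$ for every threshold $y'$ with $L(y')\ne\emptyset$. In particular $\oL(y)$ is connected, since either $y=h$, or $\oL(y)=L(y+\eps(h-y))$ for small $\eps>0$.

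It remains to find a threshold $y'$ for which $L(y')$ is a point. The thresholds $z\ge0$ with $L(z)=\emptyset$ form a compact set containing $0$. Choose $z$ in this set with the largest sum of coordinates. As $z\ne h$, the inequality \eqref{eq:threshold} for $z$ is strict at some $t$. So $y'=z+\eps\alpha_t$ is a threshold for small $\eps>0$. By the choice of $z$, the complex $L(y')$ is nonempty, and hence connected. All its vertices have type $t$, so it is a point.

\smallskip\noindent\emph{Step 4: the non-finitary case.}
Let $y$ be a threshold. For $n\ge0$, let $U_n$ be the full subcomplex on the vertices $B_{T-t}\,g$ such that $\dv_tH^k(gX)=0$ for all $k>n$. Then $U_0=\bigcup_{m\ge0}L(y+m\delta)$, so $L(y)\subset U_0$ is good by Step 2.

Apply this to the shifted object $X[n+1]$ and its threshold $\eps\delta$. For small $\eps>0$, the low vertices are those of height zero, and they span $U_n$. The vertices of finite height span $U_{n+1}$. Thus $U_n\subset U_{n+1}$ is good.

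The union of the $U_n$ is $\AC_T$, which is connected since $|T|\ge2$. We conclude that
\begin{equation}\label{eq:all}
L(y)\simeq\AC_T\quad\text{for every $X$ and every threshold $y$ with $L(y)\neq\emptyset$.}
\end{equation}
For such $y$, the complex $\oL(y)=L(y+\eps\delta)$ is therefore connected.

Finally, take $X=E_i$ with $i$ of color $o$, and any $t\in T$. All coordinates of $\beta$ equal $2d_i$, so $d_i\alpha_t$ is a threshold. The complex $L(d_i\alpha_t)$ contains the vertex $B_{T-t}$, has only vertices of type $t$, and is connected by \eqref{eq:all}. So it is a point. By \eqref{eq:all} again, $\AC_T$ is contractible, and so is every nonempty $L(y)$, for every $X$.
\end{proof}

\section{Diagrammatics for braid groups}\label{sec:braid}

Theorem \ref{thm:sub}(2) and Lemma \ref{lem:nerve} together prove the following, which is the main result of \cite{OA1}.

\begin{thm}\label{thm:kpi1}
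The complex $\tSal$ is contractible. In particular, $\pi_2(\Sal)=0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:braid}]
The colors and orientations around a vertex determine its sign and its marked corner. So the closed diagrams of $\Bd$ are exactly the closed diagrams over $\Sal$, and the moves of Theorem \ref{thm:fenn} follow from the standard relations. The attaching map of a 3-cell $P_T$ is represented by the graph dual to the boundary of $P_T$, which is $Z_T$. By Theorem \ref{thm:kpi1} and \S\ref{sec:igusa}, every closed diagram equals the empty one in $\Bd$. Now apply Lemma \ref{lem:closed}.
\end{proof}

\section{Diagrammatics for Coxeter groups}\label{sec:cox}

As in \cite[\S6]{EW}, the theorem for $W$ rests on the contractibility of $\Cox$. We read an unoriented diagram directly in terms of the cells of $\Cox$, so the auxiliary 3-cells and half-skeletons of that paper are not needed.

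\begin{proof}[Proof of Theorem \ref{thm:cox}]
Orient each edge of $\Cox$ towards its longer vertex, and base each 2-cell at its shortest vertex. Let $Y$ be obtained from $\Cox$ by identifying all the vertices. By Lemma \ref{lem:easy}, $Y$ is homotopy equivalent to the suspension of the discrete set $W$. This is a graph, so $\pi_2(Y)=0$.

A closed diagram over $Y$ gives a closed diagram in $\Wd$: replace each label $\{w,ws\}$ by the color $s$, and forget orientations, signs and marks. The moves of Theorem \ref{thm:fenn} become consequences of the standard relations, and the attaching diagram of a 3-cell $wW_T$ becomes the unoriented $Z_T$. By \S\ref{sec:igusa}, every diagram obtained in this way equals the empty one in $\Wd$.

Every closed diagram in $\Wd$ is obtained in this way. Label its outer region by $1$, and multiply the label on the right by $s$ on crossing an edge of color $s$. This is consistent, because the plane is simply connected and $s^2=(st)^{m_{st}}=1$. Each edge now separates regions $w$ and $ws$, so it determines an edge of $\Cox$ and inherits a co-orientation. The regions around a vertex run once around a polygon $wW_{\{s,t\}}$, and this determines a 2-cell, a sign and a marked corner. We have produced a diagram over $Y$, and Lemma \ref{lem:closed} completes the proof.
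\end{proof}

\end{document}
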